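\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\newcommand{\m}{\mathrm m}
\newcommand{\q}{\mathfrak q}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Glued $RCD$ spaces]{Glued $RCD$ spaces and the mean curvature of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
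\thanks{{\it 2020 Mathematics Subject Classification.} Primary 53C21, 53C23. Keywords: metric measure space, curvature-dimension condition, gluing, doubling, Reilly formula.}

\begin{document}
\begin{abstract}
We introduce a notion of compact boundary for possibly collapsed $RCD(K,N)$ spaces, $1<N<\infty$. A boundary carries a measure $\sigma$ and a mean curvature $H$. We glue two $RCD(K,N)$ spaces by a homeomorphism of boundaries that preserves lengths and null sets. We show that the result is $RCD(K,N)$ if and only if $\sigma_0=\sigma_1$ and $H_0+H_1\geq0$. Moreover, the double along an arbitrary compact null set is $RCD(K,N)$ if and only if this set is a boundary with $H\geq 0$. This extends Ketterer's gluing criterion for weighted Riemannian manifolds and answers, for compact boundaries, his question about collapsed spaces. The main tool is a Reilly inequality on $RCD(K,N)$ spaces.
\end{abstract}
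\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

Lower curvature bounds in the sense of Alexandrov survive doubling (Perelman) and gluing along isometric boundaries (Petrunin \cite{Pet}). For Riemannian manifolds, the relevant condition is that the second fundamental forms satisfy $\Pi_0+\Pi_1\geq0$. This is due to Kosovski\u{\i} \cite{Kos} for sectional curvature and to Perelman \cite{Per} for Ricci curvature; see also \cite{Sch,PS}.

Ketterer \cite[Corollary 1.3, Theorem 1.4]{Ket} found the criterion for weighted manifolds with Bakry-Emery $N$-Ricci curvature at least $K$. Suppose that two of them are glued along compact isometric boundary components on which the weights agree, and that the remaining boundary is convex. Then the result satisfies $CD(K,N)$ exactly when $\Pi_0+\Pi_1\geq 0$ and the weighted mean curvatures satisfy $H^{\Phi_0}+H^{\Phi_1}\geq0$. Reiser and Tripaldi \cite{RT} independently proved a corresponding smoothing theorem.

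Beyond smooth spaces, Kapovitch, Ketterer and Sturm \cite{KKS} proved a gluing theorem for Alexandrov spaces that satisfy $RCD(K,N)$, and they conjectured one for noncollapsed $RCD$ spaces. Pasqualetto, Peng and Violo \cite{PPV} study necessary conditions for the double of a noncollapsed space to be $RCD$. For collapsed spaces doubling can fail, as the Grushin half plane shows \cite{RS}. Ketterer \cite[Section 1]{Ket} therefore asked whether collapsed $RCD(K,N)$ spaces have a notion of boundary for which a doubling or gluing theorem holds. In this article we give such a notion, with necessary and sufficient conditions for both constructions.

Let $K\in\mathbb R$ and $N\in(1,\infty)$. Let $(X,d,\m)$ be an $RCD(K,N)$ space; reference measures always have full support. Let $Y\subset X$ be nonempty and compact with $\m(Y)=0$, and set $\rho=d(\cdot,Y)$. The $1D$ localisation with respect to $\rho$ gives
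\[
\m=\int_Q(\gamma_\alpha)_\#(h_\alpha\,dt)\,d\q(\alpha).
\]
Here the \emph{needles} $\gamma_\alpha:[0,\ell_\alpha)\to X$ are unit speed geodesics with $\rho(\gamma_\alpha(t))=t$. We call $\gamma_\alpha(0)\in Y$ the \emph{foot point}. Since $\log h_\alpha$ is semiconcave, the \emph{mean curvature}
\[
H(\alpha)=-\lim_{t\downarrow0}(\log h_\alpha)'(t)\in[-\infty,\infty)
\]
is well defined.

\begin{definition}\label{def:b}
$Y$ is a \emph{boundary} of $X$ if
\begin{itemize}
\item[(B1)] $H$ is essentially bounded from below;
\item[(B2)] outside a $\q$-null set, different needles have different foot points;
\item[(B3)] $\liminf_{\eps\downarrow0}\eps^{-1}\m(\{\rho<\eps\})<\infty$.
\end{itemize}
The \emph{boundary measure} $\sigma$ is the image of $h_\alpha(0)\q$ under the foot point map. By (B2), $H$ is a function defined $\sigma$-a.e.\ on $Y$.
\end{definition}

These definitions of $\sigma$ and $H$ follow \cite{KetHK}. Condition (B2) says that $Y$ is one-sided. For a compact boundary component of a manifold with weight $\Phi>0$ one recovers $\sigma=\Phi\vol_Y$ and $H=H^\Phi$.

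Let $Y_i\subset X_i$, $i=0,1$, be as above, and let $\I:Y_0\to Y_1$ be a homeomorphism that preserves the lengths of curves. Consider the largest pseudo distance on $X_0\sqcup X_1$ that is at most $d_i$ on $X_i$ and vanishes on all pairs $(y,\I(y))$. The \emph{glued space} $X_0\cup_\I X_1$ is the associated metric space, with the measure $\m_0+\m_1$.

\begin{theorem}\label{th:glue}
Let $X_0,X_1$ be $RCD(K,N)$ spaces with boundaries $Y_0,Y_1$. Let $\I:Y_0\to Y_1$ be a length preserving homeomorphism such that $\I_\#\sigma_0$ and $\sigma_1$ have the same null sets. Then $X_0\cup_\I X_1$ is an $RCD(K,N)$ space if and only if
\begin{itemize}
\item[(1)] $\I_\#\sigma_0=\sigma_1$,
\item[(2)] $H_0+H_1\circ\I\geq0$ holds $\sigma_0$-a.e.
\end{itemize}
\end{theorem}

We assume neither noncollapsing nor a sectional curvature bound. We also do not assume a doubling, Poincar\'e or trace inequality for $\sigma$, and $\I$ need not be Lipschitz. The next theorem shows that Definition \ref{def:b} is forced by the doubling problem.

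\begin{theorem}\label{th:double}
Let $X$ be an $RCD(K,N)$ space and let $Y\subset X$ be any nonempty compact set with $\m(Y)=0$. The double of $X$ along $Y$ is an $RCD(K,N)$ space if and only if $Y$ is a boundary with $H\geq0$.
\end{theorem}

Together the two theorems show that doubling implies gluing.

\begin{corollary}\label{cor}
If the double of $X_i$ along $Y_i$ is $RCD(K,N)$ for $i=0,1$, then so is $X_0\cup_\I X_1$ for every homeomorphism $\I$ that preserves lengths and boundary measures.
\end{corollary}

For instance, let $X_i$ be a compact measured Gromov-Hausdorff limit, collapsed or not, of compact $N$-manifolds with Ricci curvature at least $K$ and convex boundary. Suppose that the boundaries converge to a null set $Y_i$. The doubles converge as well, so the corollary applies. The boundaries of the two approximating sequences need not be related.

No second fundamental form appears in Theorem \ref{th:glue}, because the $RCD$ condition already makes both pieces weakly convex. Our method also allows a concave smooth piece, provided the other piece compensates for it. Lower bounds for the second fundamental form in an $RCD$ space are defined in Section \ref{sec:concave}.

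\begin{theorem}\label{th:concave}
For $i=0,1$ assume one of the following.
\begin{itemize}
\item[(a)] $X_i$ is an $RCD(K,N)$ space with boundary $Y_i$, and $\Pi_i$ is a lower bound for its second fundamental form.
\item[(b)] $X_i$ is a compact connected Riemannian manifold with a smooth weight $\Phi_i>0$ and Bakry-Emery $N$-Ricci curvature at least $K$. The set $Y_i$ is a union of boundary components with second fundamental form $\Pi_i$, and all other components are convex.
\end{itemize}
Let $\I$ be a homeomorphism that preserves lengths and boundary measures. If $\Pi_0+\Pi_1\geq0$ and $H_0+H_1\geq0$ on $Y_0\simeq Y_1$, then $X_0\cup_\I X_1$ is an $RCD(K,N)$ space.
\end{theorem}

When both pieces are of type (b), this is \cite[Corollary 1.3]{Ket} for compact manifolds with positive weights.

\begin{remark}
Conditions (1) and (2) alone do not suffice for arbitrary sets $Y_i$. Double a flat obtuse triangle along a side adjacent to the obtuse angle. The needles that start in the interior of this side have $H=0$, and the others have $h_\alpha(0)=0$. But the double is a nonconvex polygon, which satisfies no $CD$ condition. Here (B1) and (B2) fail at the obtuse vertex.
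\end{remark}

\begin{remark}
As in \cite{Ket}, we glue only along compact sets. We make no claim about smooth approximations. Nor do we examine whether the boundary of every noncollapsed space satisfies Definition \ref{def:b}; compare \cite[Open Question 7.3]{BNS} and \cite{PPV}.
\end{remark}

The necessity of (1) and (2) follows from localisation along the signed distance function, as in \cite{Ket} and \cite{PPV}. For sufficiency we prove the Bochner inequality on the glued space. We couple the pieces through a Robin condition, which is the semi-permeable barrier studied for instance in \cite{Lej}, and let the coupling constant tend to infinity. On each piece we use a nonsmooth version of Reilly's formula \cite{Rei,KM}.

The paper is organised as follows. Section \ref{sec:pre} collects the results that we cite. In Section \ref{sec:bdry} we prove a Bochner inequality with a boundary layer and deduce that few needles are short. In Section \ref{sec:reilly} we prove the Reilly inequality. Theorem \ref{th:glue} is proved in Section \ref{sec:glue}, and the other two theorems in Section \ref{sec:last}.

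\section{Preliminaries}\label{sec:pre}

\subsection{Calculus on $RCD$ spaces}
Let $X$ be an $RCD(K,N)$ space with Laplacian $\Delta$ and heat flow $P_t$. We use the calculus of \cite{Gig} and write $\|\cdot\|_p$ for the norm of $L^p(\m)$. The slope and the asymptotic Lipschitz constant are denoted by $\lip$ and $\lip_a$.

$X$ is proper and locally doubling, and it supports a local $(1,1)$-Poincar\'e inequality \cite{Raj}. Hence $|\nabla v|=\lip v$ a.e.\ for Lipschitz functions \cite{Che}. For bounded $\Omega$ the restriction $W^{1,2}(X)\to L^2(\Omega)$ is compact, and $\|v\|_{L^p(\Omega)}\leq C(\|v\|_1+\|\nabla v\|_1)$ for some $p>1$ \cite{HK}.

By \cite{AGS14}, a Sobolev function with $|\nabla v|\leq1$ has a $1$-Lipschitz representative; this is the Sobolev-to-Lipschitz property. Moreover, $\Lip(P_tv)\leq Ct^{-1/2}\|v\|_\infty$ for $t\leq1$, and for Lipschitz $v\in W^{1,2}(X)$
\begin{equation}\label{eq:grad}
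(\lip P_tv)^2\leq e^{-2Kt}P_t|\nabla v|^2\quad\text{everywhere.}
\end{equation}
Set $\D=\{f\in D(\Delta):f,\Delta f\in L^\infty\}$. Writing $f=P_tf-\int_0^tP_s\Delta f\,ds$ gives
\begin{equation}\label{eq:lip}
\Lip f\leq C\big(t^{-1/2}\|f\|_\infty+t^{1/2}\|\Delta f\|_\infty\big),\qquad f\in\D,\ 0<t\leq1.
\end{equation}
Every $f\in D(\Delta)$ has a Hessian $\nabla^2f\in L^2$, which depends continuously on $f$ in the graph norm. We have $|\nabla f|\in W^{1,2}(X)$, $|\nabla|\nabla f||\leq|\nabla^2f|$ and $|\nabla f|\,d|\nabla f|=\nabla^2f(\nabla f,\cdot)$; see \cite{Gig,DGP}.

\begin{theorem}[{\cite[Proposition 3.2, Theorem 3.3]{Han}}]\label{th:han}
The local dimension $n$ of the tangent module is at most $N$. For $f\in\D$ and bounded Lipschitz $\varphi\geq0$,
\begin{multline*}
\int\Big(\varphi(\Delta f)^2+\Delta f\la\nabla f,\nabla\varphi\ra-\nabla^2f(\nabla f,\nabla\varphi)\Big)d\m\\
\geq\int\varphi\Big(|\nabla^2f|^2+\frac{(\Delta f-\tr\nabla^2f)^2}{N-n}+K|\nabla f|^2\Big)d\m .
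\end{multline*}
Where $n=N$, we have $\Delta f=\tr\nabla^2f$ and the fraction is omitted.
\end{theorem}
In \cite{Han} this is an inequality between measures for test functions. We integrate it against $\varphi$ for $P_tf$ and let $t\downarrow0$.

\begin{theorem}[\cite{EKS,AMS19,CMi,Li}]\label{th:be}
Let a complete separable metric measure space have quadratic Cheeger energy with generator $L$, the Sobolev-to-Lipschitz property, and volume growth $\m(B_r(x))\leq Ce^{Cr^2}$. Assume that
\begin{equation}\label{eq:be}
\int\Big(\tfrac12|\nabla f|^2L\varphi-\varphi\la\nabla f,\nabla Lf\ra\Big)d\m\geq\int\varphi\Big(K|\nabla f|^2+\tfrac1N(Lf)^2\Big)d\m
\end{equation}
whenever $f,\varphi\in D(L)$, $Lf\in W^{1,2}$, $\varphi,L\varphi\in L^\infty$ and $\varphi\geq0$. Then the space is $RCD(K,N)$.
\end{theorem}

\subsection{$1D$ localisation}\label{sec:loc}
Let $u$ be a $1$-Lipschitz function. A \emph{ray} is a maximal geodesic along which $u$ grows at unit rate. We assume that a.e.\ point lies on a ray of positive length, as is the case for the distance functions used below. We recall the following from \cite[Section 3]{CMo} and \cite[Section 7]{CMi}.

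For a.e.\ $x$ the set $R_u(x)=\{y:|u(x)-u(y)|=d(x,y)\}$ is a single ray. There is an essentially unique disintegration $\m=\int_Q(\gamma_\alpha)_\#(h_\alpha dt)\,d\q$ along rays with disjoint interiors, which we parametrise by the values of $u$. Each $h_\alpha$ is a \emph{$CD(K,N)$ density}: it is positive and continuous in the interior of its interval, and
\[
\big(h_\alpha^{1/(N-1)}\big)''+\tfrac K{N-1}h_\alpha^{1/(N-1)}\leq0 .
\]
In particular $(\log h_\alpha)''\leq-K$.

\begin{lemma}\label{lem:diff}
Let $v\in W^{1,2}(X)$ and $f\in D(\Delta)$. For $\q$-a.e.\ $\alpha$ we have $v\circ\gamma_\alpha\in W^{1,2}_{loc}$ and $f\circ\gamma_\alpha\in W^{2,2}_{loc}$, with
\[
(v\circ\gamma_\alpha)'=\la\nabla v,\nabla u\ra\circ\gamma_\alpha,\qquad (f\circ\gamma_\alpha)''=\nabla^2f(\nabla u,\nabla u)\circ\gamma_\alpha .
\]
\end{lemma}
\begin{proof}
Let $E\subset Q$ have finite positive measure. Suppose that on a compact interval $I$ the rays in $E$ stay in a bounded set and satisfy $c\leq h_\alpha\leq1/c$. For $0\leq\eta\in C_c^\infty(\operatorname{int}I)$ and small $|s|$, the measures
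\[
\mu_s=\int_E(\gamma_\alpha)_\#(\eta(t-s)dt)\,d\q
\]
have bounded densities and supports. The inequality $r(u(y)-u(x))\leq\frac12d(x,y)^2+\frac12r^2$ is an equality along the translation by $r$. Hence, after normalisation, $(\mu_s)$ is a Wasserstein geodesic with velocity $\nabla u$. The differentiation formulas of \cite[Section 1]{GT} state that
\[
\frac d{ds}\int v\,d\mu_s=\int\la\nabla v,\nabla u\ra d\mu_s,\qquad \frac{d^2}{ds^2}\int f\,d\mu_s=\int\nabla^2f(\nabla u,\nabla u)\,d\mu_s .
\]
Since $E$, $I$ and $\eta$ are arbitrary, these identify the distributional derivatives.
\end{proof}

\subsection{Sobolev functions on $Y$}\label{sec:sob}
For a finite measure $\sigma$ on a compact set $Y\subset X$, let $W^{1,2}(Y)$ be the Sobolev space of $(Y,d,\sigma)$, with minimal weak upper gradient $|\nabla_Yu|$. It depends only on $\sigma$, the curves in $Y$ and their lengths.

We apply \cite[Theorem 7.4, Section 8.3]{AGS13} to $(X,d,\sigma)$. The energy $\int|\nabla_Yu|^2d\sigma$ is lower semicontinuous in $L^2(\sigma)$. For bounded $u\in W^{1,2}(Y)$ there are uniformly bounded Lipschitz functions $k_j$ on $X$ with bounded support, nonnegative if $u$ is, such that
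\begin{equation}\label{eq:dens}
k_j\to u\text{ in }L^2(\sigma),\qquad\int(\lip_ak_j)^2d\sigma\to\int|\nabla_Yu|^2d\sigma .
\end{equation}

\section{Boundaries}\label{sec:bdry}

In this section $Y$ is a nonempty compact null set that satisfies (B1). Constants $C$ depend only on $X$ and $Y$.

\subsection{The Neumann condition}
By (B1) we have $0<h_\alpha(0)<\infty$. We rescale $\q$ so that $h_\alpha(0)=1$, and set $h_\alpha(t)=0$ for $t\geq\ell_\alpha$. By (B1) and the $CD(K,N)$ inequality,
\begin{equation}\label{eq:h}
\begin{aligned}
&h_\alpha(t)\leq e^{C(t-s)}h_\alpha(s)&&\text{for }0\leq s\leq t\leq2,\\
&h_\alpha(t)\geq1/C&&\text{for }t\leq\min\{1,\ell_\alpha/2\}.
\end{aligned}
\end{equation}
Fatou's lemma gives $\q(Q)\leq\liminf\eps^{-1}\m(\{\rho<\eps\})$, so (B3) implies that $\sigma$ is finite. We write
\[
v'=\la\nabla v,\nabla\rho\ra,\qquad f''=\nabla^2f(\nabla\rho,\nabla\rho),\qquad\nabla^\top v=\nabla v-v'\nabla\rho .
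\]
For $0<\eps<1$ we define two functions that vanish outside $\{\rho<\eps\}$:
\[
V=\frac1\eps1_{\{\rho<\eps\}},\qquad\omega(\gamma_\alpha(t))=1-\frac{h_\alpha(\eps)}{h_\alpha(t)}\in[-C\eps,1]\quad(t<\eps).
\]
For $F\in L^2(\m)$ set $JF(\gamma_\alpha(t))=\int_0^t|F(\gamma_\alpha(s))|ds$. The Cauchy-Schwarz inequality and \eqref{eq:h} give
\begin{equation}\label{eq:hardy}
\int V(JF)^2d\m\leq C\eps\|F\|_2^2 .
\end{equation}
For $f\in\D$ the function $f'$ is bounded, and on a.e.\ needle it is absolutely continuous up to $t=0$. We consider the Neumann condition
\begin{equation}\label{eq:N}
f'(\gamma_\alpha(0+))=0\quad\text{for every }f\in\D\text{ and }\q\text{-a.e. }\alpha .
\end{equation}

\begin{lemma}
If $Y$ is a boundary, then \eqref{eq:N} holds.
\end{lemma}
\begin{proof}
Let $\varphi$ be Lipschitz and $\chi=(1-\rho/\eps)^+$. Then
\[
\int V\varphi f'd\m=\int\chi\big(\varphi\Delta f+\la\nabla\varphi,\nabla f\ra\big)d\m\to0 .
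\]
Since $\q$ is finite, the left side tends to $\int\varphi(\gamma_\alpha(0))f'(\gamma_\alpha(0+))d\q$. The claim follows from (B2), because $\varphi$ is arbitrary.
\end{proof}

\subsection{A Bochner inequality with a boundary layer}
\begin{proposition}\label{prop:layer}
Assume {\rm(B1)} and \eqref{eq:N}. Let $f\in\D$, and let $w$ and $\varphi\geq0$ be bounded Lipschitz functions. Set
\begin{gather*}
S=Vw,\qquad a=\Delta f-S,\qquad A=\nabla^2f-S\,d\rho\otimes d\rho,\\
\Theta=|A|^2+\frac{(a-\tr A)^2}{N-n}+2\omega S^2+2\omega S\,A(\nabla\rho,\nabla\rho).
\end{gather*}
Then
\begin{multline}\label{eq:layer}
\int\Big(\varphi a^2+a\la\nabla f,\nabla\varphi\ra-A(\nabla f,\nabla\varphi)-K\varphi|\nabla f|^2\Big)d\m\geq\int\varphi\Theta\,d\m\\
+\int V\Big(2\varphi\la\nabla^\top w,\nabla^\top f\ra+w\la\nabla^\top\varphi,\nabla^\top f\ra+2\omega(\varphi w)'f'\Big)d\m .
\end{multline}
\end{proposition}
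\begin{proof}
We have $(\Delta f)^2=a^2+2S\Delta f-S^2$, $|\nabla^2f|^2=|A|^2+2Sf''-S^2$ and $\Delta f-\tr\nabla^2f=a-\tr A$. By Theorem \ref{th:han}, the left side of \eqref{eq:layer} is therefore at least
\begin{equation}\label{eq:mid}
\int\Big(\varphi|A|^2+\varphi\frac{(a-\tr A)^2}{N-n}+2\varphi S(f''-\Delta f)-S\la\nabla^\top\varphi,\nabla^\top f\ra\Big)d\m .
\end{equation}
We integrate $\varphi w\Delta f$ by parts against the cutoff that decreases linearly from $1$ to $0$ on $\{\eps\leq\rho\leq\eps+r\}$, and let $r\downarrow0$. By \eqref{eq:h}, the integrable function $h_\alpha(\eps)$ dominates the boundary term up to a constant. We get
\[
-\int\varphi S\Delta f\,d\m=\int V\la\nabla(\varphi w),\nabla f\ra d\m-\frac1\eps\int_Q(\varphi wf')(\gamma_\alpha(\eps))h_\alpha(\eps)\,d\q .
\]
By \eqref{eq:N}, the last integrand equals $h_\alpha(\eps)\int_0^\eps(\varphi wf')'dt$ if $\ell_\alpha>\eps$. Otherwise it is zero and $\omega=1$ on the needle. So the last term is $-\int V(1-\omega)(\varphi wf')'d\m$, and
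\[
\int\varphi S(f''-\Delta f)d\m=\int V\Big(\la\nabla^\top(\varphi w),\nabla^\top f\ra+\omega(\varphi wf')'\Big)d\m .
\]
Insert this into \eqref{eq:mid} and use $f''=A(\nabla\rho,\nabla\rho)+S$.
\end{proof}

Since $-C\eps\leq\omega\leq1$, Young's inequality gives
\begin{equation}\label{eq:theta}
\Theta\geq(2\omega-\omega^2)S^2,\qquad\Theta\geq\tfrac13|A|^2+\tfrac12\omega^+S^2-C\eps S^2 .
\end{equation}
On $\{\rho>\eps\}$ we have $\Theta\geq\max\{|\nabla|\nabla f||^2,a^2/N\}$. Integrating $f''$ along needles also gives
\begin{equation}\label{eq:fprime}
|f'|\leq\|w\|_\infty+J|A| .
\end{equation}

\subsection{Short needles}
The next estimate takes the place of a trace inequality.

\begin{proposition}\label{prop:short}
Assume {\rm(B1)} and \eqref{eq:N}. Then {\rm(B3)} holds, and $\q(\{\ell_\alpha\leq\eps\})\leq C\eps$ for all $\eps>0$.
\end{proposition}
\begin{proof}
Set $c=c(\eps)=\int Vd\m$. By \eqref{eq:h}, $c$ is bounded away from zero on $(0,1)$. Let $f=-(1-\Delta)^{-1}V\in\D$, so that $\|f\|_1\leq c$. Put $v=f^2+|\nabla f|^2$ and $E=\int v\,d\m$. Proposition \ref{prop:layer} with $w=\varphi=1$ and $a=f$, together with \eqref{eq:theta}, gives
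\begin{equation}\label{eq:mink}
\|A\|_2^2+\int\omega^+V^2d\m\leq C(E+c).
\end{equation}

{\bf 1.} We show that $E\leq Cc^2$ for small $\eps$. We have
\[
|\nabla v|\leq2|f||\nabla f|+2|A||\nabla f|+2V|f'| .
\]
By \eqref{eq:hardy}, \eqref{eq:fprime} and \eqref{eq:mink}, it follows that $\|\nabla v\|_1\leq C(E+c)$. By the Sobolev and H\"older inequalities and $\m(Y)=0$, we can fix $s\in(0,1)$, independent of $\eps$, such that
\[
\int_{\{\rho<s\}}v\,d\m\leq\tfrac14(E+c).
\]
For $\eps<s/2$ we have $\Delta f=f$ on $\{\rho>s/2\}$. The Caccioppoli inequality gives
\[
\int_{\{\rho\geq s\}}v\,d\m\leq C\int_{\{\rho<1\}}f^2d\m\leq\tfrac14E+C\|f\|_1^2 .
\]
The second inequality is Ehrling's lemma for the compact map $W^{1,2}(X)\to L^2(\{\rho<1\})$. Adding the two estimates proves the claim.

{\bf 2.} The function $c(\eps)=\eps^{-1}\int_0^\eps\int_Qh_\alpha(t)\,d\q\,dt$ is locally Lipschitz. For a.e.\ small $\eps$,
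\[
-c'(\eps)=\frac1{\eps^2}\int_Q\int_0^\eps\big(h_\alpha(t)-h_\alpha(\eps)\big)dt\,d\q=\int\omega V^2d\m\leq Cc^2 .
\]
Thus $(1/c)'\leq C$, and for $\eps<\eps_1$
\[
\frac1{c(\eps)}\geq\eps_1\Big(\frac1{\m(\{\rho<\eps_1\})}-C\Big).
\]
The right side is positive if $\eps_1$ is small. So $c$ is bounded, which gives (B3) and $\q(Q)<\infty$.

{\bf 3.} Now \eqref{eq:mink} gives $\int\omega^+V^2d\m\leq C$. On a needle with $\eps/2<\ell_\alpha\leq\eps$ we have $\omega=1$ and $\int h_\alpha dt\geq\eps/C$. Hence $\q(\{\eps/2<\ell_\alpha\leq\eps\})\leq C\eps$ for small $\eps$. Summing over dyadic scales finishes the proof.
\end{proof}

\subsection{Traces}
From now on $Y$ is a boundary. We index the needles by their foot points $y\in Y$, so that $\q=\sigma$. The measure $\sigma$ has support $Y$, because the needles that meet $B_r(y)$ start in $B_{2r}(y)$.

For a function $u$ on $X$ we define $u^{(\eps)}(y,s)=u(\gamma_y(\eps s))$ on $Y\times(0,1)$, with the value $0$ if $\eps s\geq\ell_y$. Then
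\begin{equation}\label{eq:blow}
\int Vu\,d\m=\int_Y\int_0^1u^{(\eps)}h_y(\eps s)\,ds\,d\sigma,
\end{equation}
and $h_y(\eps s)\to1$ boundedly as $\eps\downarrow0$.

Call $(u,b,F)$ a \emph{trace triple} if $|u(\gamma_y(t))-b(y)|\leq JF(\gamma_y(t))$ for a.e.\ $(y,t)$. By \eqref{eq:h} and \eqref{eq:hardy}, such a triple satisfies
\begin{equation}\label{eq:trace}
\int_{\{\ell_y>2\eps\}}\int_0^1|u^{(\eps)}-b|^2ds\,d\sigma\leq C\eps\|F\|_2^2 .
\end{equation}
Since $\sigma(\{\ell_y\leq2\eps\})\to0$, this immediately gives the following lemma.

\begin{lemma}\label{lem:trace}
Let $(u_j,b_j,F_j)$ be trace triples with $\|F_j\|_2$ bounded.
\begin{itemize}
\item[(i)] If $\eps_j\to0$, then $u_j^{(\eps_j)}-b_j\to0$ in measure on $Y\times(0,1)$.
\item[(ii)] If $u_j\to0$ in $L^2(\{\rho<1\})$, then $b_j\to0$ in measure on $Y$.
\end{itemize}
\end{lemma}

We use two kinds of triples. First, each $v\in W^{1,2}(X)$ has the \emph{trace} $Tv(y)=\lim_{t\downarrow0}v(\gamma_y(t))$, and $(v,Tv,|\nabla v|)$ is a trace triple. By (ii), weak convergence in $W^{1,2}(X)$ implies convergence of the traces in measure. We usually write $v$ for $Tv$ in expressions on $Y$.

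Second, let $f\in\D$ and $A=\nabla^2f-S\,d\rho\otimes d\rho$ for any $S\in L^2(\m)$. Along needles,
\[
(|\nabla^\top f|^2)'=2\nabla^2f(\nabla f,\nabla\rho)-2f'f''=2A(\nabla^\top f,\nabla\rho).
\]
Together with \eqref{eq:N}, this shows that
\begin{equation}\label{eq:triple}
\big(|\nabla^\top f|,\ T|\nabla f|,\ |A|\big)\text{ is a trace triple.}
\end{equation}

\begin{lemma}\label{lem:remove}
If $v\in L^2(\m)\cap W^{1,2}_{loc}(X\setminus Y)$ and $|\nabla v|\in L^2(\m)$, then $v\in W^{1,2}(X)$.
\end{lemma}
\begin{proof}
By truncation we may assume that $v$ is bounded. Let $\chi$ be the cutoff that increases linearly from $0$ to $1$ on $\{\eps\leq\rho\leq2\eps\}$. For $f\in\D$ we have $|f'|\leq J|\nabla^2f|$, so \eqref{eq:hardy} gives
\[
\int|v\la\nabla\chi,\nabla f\ra|\,d\m\leq C\|v\|_{L^2(\{\rho<2\eps\})}\|\nabla^2f\|_2\to0 .
\]
Hence $-\int v\Delta f\,d\m=\int\la\nabla v,\nabla f\ra d\m$. For $f=(1-t\Delta)^{-1}v$ the left side is at least $\|\nabla f\|_2^2$. Thus $\|\nabla f\|_2\leq\|\nabla v\|_2$, and we let $t\downarrow0$.
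\end{proof}

\section{A Reilly inequality}\label{sec:reilly}

Let $\tau,\lambda>0$, $g\in L^2\cap L^\infty(\m)$ and $k\in L^\infty(\sigma)$. The \emph{Robin solution} with these data is the minimiser $f\in W^{1,2}(X)$ of
\[
\int\big(|\nabla f|^2+\tau(f-g)^2\big)d\m+\lambda\int_Y(f-k)^2d\sigma .
\]
It exists by Lemma \ref{lem:trace} and Fatou's lemma. By truncation, $|f|\leq\max\{\|g\|_\infty,\|k\|_\infty\}$, and $f\geq0$ if $g,k\geq0$. Set
\[
a=\tau(f-g),\qquad w=\lambda(Tf-k).
\]
Then $f$ is the unique bounded solution of
\begin{equation}\label{eq:weak}
\int\big(\la\nabla f,\nabla u\ra+au\big)d\m+\int_Ywu\,d\sigma=0\qquad\forall u\in W^{1,2}(X)\cap L^\infty .
\end{equation}
So $a$ plays the role of the Laplacian and $w$ that of the inner normal derivative. The solution is linear in $(g,k)$. For $g=0$, the norms $\|f\|_{W^{1,2}}$ and $\|Tf\|_{L^2(\sigma)}$ are at most a constant times $\|k\|_{L^2(\sigma)}$.

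We call a Robin solution \emph{regular} if $k\in W^{1,2}(Y)\cap L^\infty(\sigma)$. We define
\[
B_\varphi(f,a)=\int\Big(\varphi a^2+a\la\nabla f,\nabla\varphi\ra-|\nabla f|\la\nabla|\nabla f|,\nabla\varphi\ra-K\varphi|\nabla f|^2\Big)d\m .
\]

\begin{theorem}\label{th:reilly}
Let $Y$ be a boundary of $X$. Then $W^{1,2}(Y)$ is a Hilbert space. Every regular Robin solution $f$ satisfies $Tf\in W^{1,2}(Y)$, $|\nabla f|\in W^{1,2}(X)\cap L^4(\m)$ and
\begin{equation}\label{eq:pyth}
(T|\nabla f|)^2=|\nabla_Yf|^2+w^2 .
\end{equation}
Let $\kappa\in L^\infty(\sigma)$ with $\kappa\leq H$. Let $\varphi$ be either $1$ or a regular Robin solution whose data are nonnegative and otherwise arbitrary. Then
\begin{equation}\label{eq:reilly}
B_\varphi(f,a)\geq\int\varphi R\,d\m+\int_Y\Big(2\varphi\la\nabla_Yw,\nabla_Yf\ra+w\la\nabla_Y\varphi,\nabla_Yf\ra+\kappa\varphi w^2\Big)d\sigma ,
\end{equation}
both for $R=|\nabla|\nabla f||^2$ and for $R=a^2/N$.
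\end{theorem}

Set
\[
M(f)=\|a\|_2^2+|K|\|\nabla f\|_2^2+C_0\int_Yw^2d\sigma,
\]
where $C_0$ is a large constant that depends only on $X$ and $Y$. Since $2\la\xi-\eta,\xi\ra\geq|\xi|^2-|\eta|^2$, inequality \eqref{eq:reilly} with $\varphi=1$ implies
\begin{equation}\label{eq:contr}
\|\nabla|\nabla f|\|_2^2+\lambda\int_Y|\nabla_Yf|^2d\sigma\leq\lambda\int_Y|\nabla_Yk|^2d\sigma+M(f).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:reilly}]
{\bf 1. Approximation by a layer.} Let $k$ be a bounded Lipschitz function on $X$. Let $f_\eps\in\D$ solve
\[
\Delta f_\eps=a_\eps+Vw_\eps,\qquad a_\eps=\tau(f_\eps-g),\qquad w_\eps=\lambda(f_\eps-k).
\]
These functions are bounded in $W^{1,2}(X)$. They satisfy $|f_\eps|\leq\max\{\|g\|_\infty,\|k\|_\infty\}$, and they are nonnegative if the data are. By Lemma \ref{lem:trace} and \eqref{eq:blow}, every weak limit solves \eqref{eq:weak}. Testing the two equations with $f_\eps$ and $f$ shows that the norms converge. Hence $f_\eps\to f$ in $W^{1,2}(X)$, and $w_\eps^{(\eps)}\to w$ boundedly in measure.

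Let $A_\eps=\nabla^2f_\eps-Vw_\eps\,d\rho\otimes d\rho$. For bounded Lipschitz $\varphi$, \eqref{eq:hardy} and \eqref{eq:fprime} give
\begin{equation}\label{eq:err}
\int V|\omega(\varphi w_\eps)'f_\eps'|\,d\m\leq C'\int V|\omega|\,d\m+C'\eps\|A_\eps\|_2^2 ,
\end{equation}
with $C'$ independent of $\eps$. By \eqref{eq:blow}, $\int V|\omega|d\m\to0$. We apply \eqref{eq:layer} with $\varphi=1$, use the second bound in \eqref{eq:theta}, and absorb the last term of \eqref{eq:err}. This yields
\begin{equation}\label{eq:apriori}
\limsup_{\eps\downarrow0}\Big(\tfrac14\|A_\eps\|_2^2+\lambda\int V|\nabla^\top f_\eps|^2d\m\Big)\leq\lambda\Lambda(k)+M(f),
\end{equation}
where $\Lambda(k)=\limsup_{\eps\downarrow0}\int V|\nabla k|^2d\m$. By \eqref{eq:blow}, $\Lambda(k)\leq\int(\lip_ak)^2d\sigma$. If $k\in\D$, then $\Lambda(k)=\int(T|\nabla k|)^2d\sigma$.

We claim that
\begin{equation}\label{eq:bounds}
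\limsup_{\eps\downarrow0}\Big(\int_Y(T|\nabla f_\eps|)^2d\sigma+\|\nabla f_\eps\|_4\Big)
\end{equation}
is bounded in terms of $X,Y,\tau,\lambda,g,\|k\|_\infty$ and $\Lambda(k)$. The part of the integral over $\{\ell_y>2\eps\}$ is controlled by \eqref{eq:trace}, \eqref{eq:triple} and \eqref{eq:apriori}. The complementary set has measure $O(\eps)$ by Proposition \ref{prop:short}. On it we use $(\Lip f_\eps)^2=O(1/\eps)$, which is \eqref{eq:lip} with $t=\eps$.

For the $L^4$ norm we integrate by parts, as in \cite{AMS16}:
\[
\|\nabla f_\eps\|_4^4\leq\|f_\eps\|_\infty\Big(\big(\|a_\eps\|_2+2\|A_\eps\|_2\big)\|\nabla f_\eps\|_4^2+3\|w_\eps\|_\infty\int V|\nabla f_\eps|^2d\m\Big).
\]
The last integral is controlled by \eqref{eq:hardy}, \eqref{eq:fprime} and \eqref{eq:apriori}. This proves the claim.

\smallskip
{\bf 2. The gradient on $Y$.} We show that
\begin{equation}\label{eq:ident}
|\nabla_Yu|=T|\nabla u|\qquad\text{for }u\in\D .
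\end{equation}
By \eqref{eq:grad}, $|\nabla_YP_tu|^2\leq e^{-2Kt}P_t|\nabla u|^2$ on $Y$. As $|\nabla u|^2\in W^{1,2}(X)\cap L^\infty$, the right side converges boundedly in measure to $(T|\nabla u|)^2$. Also $P_tu\to u$ uniformly. This proves ``$\leq$''.

For the converse fix $\lambda$, and take $\tau=1$ and $g=u-\Delta u$. The Robin solution for $k=u$ is $u$ itself, with $w=0$. Choose $k_j\to u$ as in \eqref{eq:dens}. The corresponding Robin solutions converge to $u$ in $W^{1,2}(X)$, and their traces converge in $L^2(\sigma)$.

By Step 1 we can choose $\eps_j\to0$ so that the layer solutions $u_j$ with data $k_j$ and width $\eps_j$ converge to $u$ in $W^{1,2}(X)$, have tensors $A_j$ bounded in $L^2$, and satisfy
\[
\limsup_j\int V|\nabla^\top u_j|^2d\m\leq\int_Y|\nabla_Yu|^2d\sigma+\frac1\lambda\big(\|\Delta u\|_2^2+|K|\|\nabla u\|_2^2\big).
\]
Apply both parts of Lemma \ref{lem:trace} to the triple \eqref{eq:triple} of $u_j-u$. This gives $|\nabla^\top(u_j-u)|^{(\eps_j)}\to0$ in measure, and therefore $|\nabla^\top u_j|^{(\eps_j)}\to T|\nabla u|$. By Fatou's lemma the left side above is at least $\int(T|\nabla u|)^2d\sigma$. Letting $\lambda\to\infty$ proves \eqref{eq:ident}.

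If $k$ is Lipschitz with bounded support, then $k_t=t^{-1}\int_t^{2t}P_sk\,ds$ belongs to $\D$. By \eqref{eq:grad}, its slope is bounded and $\limsup_{t\downarrow0}\lip k_t\leq\lip_ak$ pointwise. So by \eqref{eq:dens} the restrictions of functions in $\D$ are dense in energy in $W^{1,2}(Y)$.

On these restrictions the energy is quadratic by \eqref{eq:ident}. By lower semicontinuity the parallelogram inequality, and hence the parallelogram law, holds on all of $W^{1,2}(Y)$. Thus $W^{1,2}(Y)$ is a Hilbert space and the approximation is strong. It preserves uniform bounds and nonnegativity.

\smallskip
{\bf 3. The case $k\in\D$, with $\varphi=1$ or $0\leq\varphi\in\D$.} By \eqref{eq:bounds} and \eqref{eq:ident}, the functions $f_\eps$ are bounded in $W^{1,2}(Y)$. So they converge weakly there to $Tf$. Lemma \ref{lem:trace}(ii), applied to the triple \eqref{eq:triple} of $f_\eps-f_{\eps'}$, shows that $\nabla_Yf_\eps$ is Cauchy in measure. Being bounded in $L^2(\sigma)$, it converges to $\nabla_Yf$ in $L^1(\sigma)$. Lemma \ref{lem:trace}(i) now gives
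\begin{equation}\label{eq:conv}
|\nabla^\top(f_\eps+u)|^{(\eps)}\to|\nabla_Y(f+u)|\quad\text{in measure, for every }u\in\D .
\end{equation}

On $\{\rho>\eps\}$ we have $|\nabla|\nabla f_\eps||\leq|A_\eps|$. By \eqref{eq:apriori} and Lemma \ref{lem:remove}, $|\nabla f|\in W^{1,2}(X)$, and $1_{\{\rho>\eps\}}\nabla|\nabla f_\eps|$ converges weakly in $L^2$ to $\nabla|\nabla f|$.

To prove \eqref{eq:pyth}, set $b_\eps(y)=\int_0^1w_\eps^{(\eps)}(y,s)ds$, which converges to $w$ in measure. For $\eps<t<\ell_y$ we have $|f'_\eps-b_\eps(y)|\leq J|A_\eps|$ at $\gamma_y(t)$. Together with \eqref{eq:triple}, this gives
\[
\Big||\nabla f_\eps|(\gamma_y(t))-\big(|\nabla_Yf_\eps|^2+b_\eps^2\big)^{1/2}(y)\Big|\leq2J|A_\eps|(\gamma_y(t)).
\]
Square this, integrate over $\{\ell_y>2r\}\times(\eps,r)$, and let $\eps\downarrow0$. Fatou's lemma and \eqref{eq:hardy} yield
\[
\int_{\{\ell_y>2r\}}\int_0^1\Big||\nabla f|^{(r)}-\big(|\nabla_Yf|^2+w^2\big)^{1/2}\Big|^2ds\,d\sigma=O(r).
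\]
Letting $r\downarrow0$ gives \eqref{eq:pyth}.

It remains to pass to the limit in \eqref{eq:layer}. We treat its terms in turn.
\begin{itemize}
\item The left side tends to $B_\varphi(f,a)$. Indeed, $A_\eps(\nabla f_\eps,\cdot)=|\nabla f_\eps|\,d|\nabla f_\eps|$ on $\{\rho>\eps\}$. The contribution of $A_\eps$ on $\{\rho<\eps\}$ vanishes, since $\|\nabla f_\eps\|_{L^2(\{\rho<\eps\})}\to0$.
\item The lower limit of $\int_{\{\rho>\eps\}}\varphi\Theta\,d\m$ is at least $\int\varphi R\,d\m$, for either choice of $R$.
\item On $\{\rho<\eps\}$ we use $\Theta\geq(2\omega-\omega^2)V^2w_\eps^2$. The functions
\[
\frac{(2\omega-\omega^2)^{(\eps)}}\eps=\frac1\eps\Big(1-\frac{h_y(\eps)^2}{h_y(\eps s)^2}\Big)
\]
are uniformly bounded from below and converge a.e.\ to $2H(y)(1-s)$. By \eqref{eq:blow} and Fatou's lemma, the lower limit of this part is at least $\int\varphi Hw^2d\sigma$.
\item The tangential integrand is $2\lambda\varphi|\nabla^\top f_\eps|^2$ plus terms bounded by a constant times $|\nabla^\top f_\eps|$. After the substitution \eqref{eq:blow}, all these terms converge in measure, by \eqref{eq:conv} and polarisation. The first is nonnegative, and the others are uniformly integrable by \eqref{eq:apriori}. So the lower limit is at least the sum of the two tangential terms in \eqref{eq:reilly}.
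\item The last term tends to zero by \eqref{eq:err}.
\end{itemize}
This proves \eqref{eq:reilly}, and hence \eqref{eq:contr}, in the present case.

\smallskip
{\bf 4. General $k$ and $\varphi$.} Let $k\in W^{1,2}(Y)\cap L^\infty$. By Step 2 there are uniformly bounded $k_j\in\D$ that converge to $k$ in $W^{1,2}(Y)$. Their Robin solutions $f_j$ converge to $f$ in $W^{1,2}(X)$ and in $L^2(\sigma)$. By \eqref{eq:contr} applied to differences, they also converge in $W^{1,2}(Y)$. By \eqref{eq:contr} and \eqref{eq:bounds}, $|\nabla f_j|$ is bounded in $W^{1,2}(X)\cap L^4$. All assertions therefore pass to the limit, for $\varphi=1$ and for $0\leq\varphi\in\D$.

Finally, fix $f$. Let $\varphi_j\to\varphi$ in $W^{1,2}(X)$, and suppose that
\[
\|\varphi_j\|_\infty+\|\nabla\varphi_j\|_4+\|\varphi_j\|_{W^{1,2}(Y)}
\]
is bounded. Then both sides of \eqref{eq:reilly} converge, because $|\nabla f|\,|\nabla|\nabla f||\in L^{4/3}$ and $w$ is bounded. By \eqref{eq:bounds}, a Robin solution with nonnegative data and $k\in\D$ is such a limit of nonnegative functions in $\D$. By the previous paragraph, every regular Robin solution with nonnegative data is such a limit of these. This completes the proof.
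\end{proof}

\section{Proof of Theorem \ref{th:glue}}\label{sec:glue}

We identify $Y_0$ and $Y_1$ through $\I$ and write $Y$ for both. In Sections \ref{sec:coupled}--\ref{sec:concl} we assume (1) and (2), and we write $\sigma=\sigma_0=\sigma_1$. Since $\I$ preserves lengths, both pieces induce the same space $W^{1,2}(Y)$ and the same $|\nabla_Y\cdot|$. If $-C_1$ is a lower bound for $H_0$ and $H_1$, then $\kappa=\min\{H_0,C_1\}$ is bounded and satisfies
\[
\kappa\leq H_0,\qquad-\kappa\leq H_1 .
\]

\subsection{The coupled Robin problem}\label{sec:coupled}
Let $\m=\m_0+\m_1$ and $W=W^{1,2}(X_0)\times W^{1,2}(X_1)$. For $f=(f_0,f_1)\in W$ write $[f]=Tf_0-Tf_1$. By Lemma \ref{lem:trace}, the subspace $\F=\{f\in W:[f]=0\}$ is closed. So $\int|\nabla f|^2d\m$ is a Dirichlet form on $L^2(\m)$ with domain $\F$. Let $L$ be its generator.

\begin{lemma}\label{lem:coupled}
Let $\tau>0$, $g\in L^2\cap L^\infty(\m)$ and $f=\tau(\tau-L)^{-1}g$. For $\lambda\geq1$ set $\delta=\lambda^{-1/2}$. There is a pair $f^\lambda\in W$ of regular Robin solutions with $|f^\lambda|\leq\|g\|_\infty$ and
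\[
a^\lambda=\tau(f^\lambda-g),\qquad w_0=\lambda[f^\lambda]+\delta f_0^\lambda,\qquad w_1=-\lambda[f^\lambda]+\delta f_1^\lambda .
\]
Their data are nonnegative if $g$ is. Define on $Y$
\[
e_\lambda=\lambda[f^\lambda]^2+\delta\sum_i(f^\lambda_i)^2,\qquad E_\lambda=\lambda|\nabla_Y[f^\lambda]|^2+\delta\sum_i|\nabla_Yf_i^\lambda|^2 .
\]
Then the following hold, with $C$ independent of $\lambda$.
\begin{itemize}
\item[(i)] As $\lambda\to\infty$, $f^\lambda\to f$ in $W$, $\int e_\lambda d\sigma\to0$ and $\int|w_0^2-w_1^2|d\sigma\to0$.
\item[(ii)] The pair $u^\lambda=|\nabla f^\lambda|$ satisfies
\[
\|u^\lambda\|_W^2+\int_Y\big(E_\lambda+\lambda[u^\lambda]^2\big)d\sigma\leq C .
\]
In particular $|\nabla f|\in\F$.
\item[(iii)] For every $v\in W$,
\[
\int|\nabla f^\lambda|^2v^2d\m+\int_Ye_\lambda v_0^2\,d\sigma\leq C\Big(\|v\|_W^2+\lambda\int_Y[v]^2d\sigma\Big).
\]
In particular $\|\nabla f^\lambda\|_4\leq C$.
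\end{itemize}
\end{lemma}
\begin{proof}
Let $\theta=\lambda/(\lambda+\delta)<1$. Given $(k_0,k_1)$ with $|k_i|\leq\|g\|_\infty$, let $F_i$ be the Robin solution on $X_i$ with data $(\tau,\lambda+\delta,g,k_i)$. The map
\[
(k_0,k_1)\mapsto(\theta\,TF_1,\theta\,TF_0)
\]
preserves this bound and is a contraction in $L^\infty(\sigma)^2$. Its iterates, started at $0$, are nonnegative if $g$ is. By \eqref{eq:contr} and $\theta<1$, they stay bounded in $W^{1,2}(Y)^2$. Hence the fixed point is regular, and it defines $f^\lambda$.

(i) Adding the two equations \eqref{eq:weak} gives, for bounded $v\in W$,
\begin{equation}\label{eq:weak2}
\int\big(\la\nabla f^\lambda,\nabla v\ra+a^\lambda v\big)d\m+\int_Y\Big(\lambda[f^\lambda][v]+\delta\sum_if_i^\lambda v_i\Big)d\sigma=0 .
\end{equation}
Taking $v=f^\lambda$ we obtain
\[
\|\nabla f^\lambda\|_2^2+\tau\|f^\lambda\|_2^2+\int_Y e_\lambda d\sigma=\tau\int gf^\lambda d\m .
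\]
So $f^\lambda$ is bounded in $W$ and every weak limit lies in $\F$. Testing \eqref{eq:weak2} with $v\in\F$ identifies the limit as $f$. The right side above then tends to $\|\nabla f\|_2^2+\tau\|f\|_2^2$. This forces strong convergence and $\int e_\lambda d\sigma\to0$. Finally, $|w_0+w_1|\leq C\delta$, so
\[
|w_0^2-w_1^2|\leq C\delta\big(\lambda|[f^\lambda]|+\delta\big)\leq C(e_\lambda^{1/2}+\delta^2).
\]

(ii) We have $\sum_i\la\nabla_Yw_i,\nabla_Yf_i^\lambda\ra=E_\lambda$. Adding \eqref{eq:reilly} for both pieces, with $\varphi=1$, gives
\begin{equation}\label{eq:sum1}
\|\nabla u^\lambda\|_2^2+\int_Y\big(2E_\lambda+\kappa(w_0^2-w_1^2)\big)d\sigma\leq\|a^\lambda\|_2^2+|K|\|\nabla f^\lambda\|_2^2\leq C .
\end{equation}
By \eqref{eq:pyth}, $|[u^\lambda]|\leq|\nabla_Y[f^\lambda]|+|w_0+w_1|$. Thus $\lambda[u^\lambda]^2\leq2E_\lambda+C$, which proves the estimate. The weak limit $|\nabla f|$ of $u^\lambda$ has matching traces by Lemma \ref{lem:trace}.

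(iii) By truncation we may assume that $v$ is bounded. We test \eqref{eq:weak2} with $f^\lambda v^2$ and use the identity
\[
[f^\lambda][f^\lambda v^2]=[f^\lambda v]^2-f_0^\lambda f_1^\lambda[v]^2 .
\]
Since $f^\lambda$ and $a^\lambda$ are uniformly bounded, Young's inequality bounds
\[
\int|\nabla f^\lambda|^2v^2d\m+\int_Y\Big(\lambda[f^\lambda v]^2+\delta\sum_i(f_i^\lambda v_i)^2\Big)d\sigma
\]
by the right side of (iii). Now use $[f^\lambda]v_0=[f^\lambda v]-f_1^\lambda[v]$ and $v_0=v_1+[v]$. The choice $v=u^\lambda$ gives the $L^4$ bound.
\end{proof}

\subsection{The Bochner inequality}\label{sec:bochner}
\begin{proposition}\label{prop:be}
The generator $L$ satisfies \eqref{eq:be}, with $\F$ in place of $W^{1,2}$.
\end{proposition}
\begin{proof}
Let $g,\tilde g\in L^2\cap L^\infty$ with $\tilde g\geq0$. Set $f=(1-L)^{-1}g$ and $\varphi=\tau(\tau-L)^{-1}\tilde g$. Let $f^\lambda$ and $\varphi^\mu$ be their approximations from Lemma \ref{lem:coupled}. The symbols $w_i,e_\lambda,E_\lambda$ refer to $f^\lambda$, and $B$ now denotes the sum over both pieces. By \eqref{eq:reilly},
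\begin{equation}\label{eq:three}
B_{\varphi^\mu}(f^\lambda,a^\lambda)-\frac1N\int\varphi^\mu(a^\lambda)^2d\m\geq I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&=\int_Y\sum_i\varphi_i^\mu\Big(2\la\nabla_Yw_i,\nabla_Yf_i^\lambda\ra+(-1)^i\kappa w_i^2\Big)d\sigma,\\
I_2&=\int_Y\Big\la\nabla_Y\varphi_0^\mu,\sum_iw_i\nabla_Yf_i^\lambda\Big\ra d\sigma,\\
I_3&=-\int_Yw_1\la\nabla_Y[\varphi^\mu],\nabla_Yf_1^\lambda\ra d\sigma .
\end{align*}

{\bf 1.} Fix $\lambda$ and let $\mu\to\infty$. The functions $\varphi^\mu$ are uniformly bounded and converge in $W$, with gradients bounded in $L^4$. So the left side of \eqref{eq:three} converges to the same expression with $\varphi$. By dominated convergence,
\begin{equation}\label{eq:I1}
I_1\to\int_Y\varphi\big(2E_\lambda+\kappa(w_0^2-w_1^2)\big)d\sigma .
\end{equation}
Also $I_3\to0$, since $w_1$ is bounded and $\int|\nabla_Y[\varphi^\mu]|^2d\sigma\leq C/\mu$.

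For $I_2$ put $v^\mu=|\nabla\varphi^\mu|$ and $v=|\nabla\varphi|\in\F$. We have $|\nabla_Y\varphi_0^\mu|\leq Tv_0^\mu$ and
\[
\Big|\sum_iw_i\nabla_Yf_i^\lambda\Big|=\Big|\lambda[f^\lambda]\nabla_Y[f^\lambda]+\delta\sum_if_i^\lambda\nabla_Yf_i^\lambda\Big|\leq(e_\lambda E_\lambda)^{1/2}.
\]
Apply part (iii) of Lemma \ref{lem:coupled} to $f^\lambda$ and part (ii) to $\varphi^\mu$. This shows that $e_\lambda^{1/2}Tv_0^\mu$ is bounded in $L^2(\sigma)$ for $\mu\geq\lambda$. It converges in measure, hence weakly, to $e_\lambda^{1/2}Tv$. Therefore
\[
\limsup_{\mu\to\infty}|I_2|\leq\int_Y v\,(e_\lambda E_\lambda)^{1/2}d\sigma\leq C\Big(\int_Ye_\lambda v^2d\sigma\Big)^{1/2}.
\]

{\bf 2.} Now let $\lambda\to\infty$. For $r>0$, Lemma \ref{lem:coupled}(iii) applied to $(v-r)^+\in\F$ gives
\[
\int_Ye_\lambda v^2d\sigma\leq2r^2\int_Ye_\lambda d\sigma+C\|(v-r)^+\|_W^2 .
\]
The right side tends to zero if first $\lambda\to\infty$ and then $r\to\infty$. The lower limit of the right side of \eqref{eq:I1} is nonnegative by Lemma \ref{lem:coupled}(i).

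On the left side of \eqref{eq:three}, $a^\lambda\to Lf$ in $L^2$ and $|\nabla f^\lambda|\to|\nabla f|$ weakly in $W$. Moreover $|\nabla f^\lambda|\nabla\varphi\to|\nabla f|\nabla\varphi$ in $L^2$, by the $L^4$ bounds. We conclude that
\begin{equation}\label{eq:almost}
B_\varphi(f,Lf)\geq\frac1N\int\varphi(Lf)^2d\m .
\end{equation}

{\bf 3.} Testing the equation of $\varphi$ with $\min\{|\nabla f|,r\}^2\in\F$ and letting $r\to\infty$ gives
\[
-\int|\nabla f|\la\nabla|\nabla f|,\nabla\varphi\ra d\m=\tfrac12\int|\nabla f|^2L\varphi\,d\m .
\]
If $g\in\F$, then $\varphi Lf\in\F$, and so
\[
\int\big(\varphi(Lf)^2+Lf\la\nabla f,\nabla\varphi\ra\big)d\m=-\int\varphi\la\nabla f,\nabla Lf\ra d\m .
\]
Thus \eqref{eq:almost} becomes \eqref{eq:be}. For general $f$ with $Lf\in\F$, approximate $f-Lf$ in $\F$ by its truncations. For general $\varphi$, take $\tilde g=\varphi$ and let $\tau\to\infty$. Then the resolvents and their images under $L$ converge boundedly in measure to $\varphi$ and $L\varphi$.
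\end{proof}

\subsection{Sufficiency}\label{sec:concl}
Let $X=X_0\cup_\I X_1$. The signed distance $u$, equal to $\rho_0$ on $X_0$ and to $-\rho_1$ on $X_1$, is $1$-Lipschitz on $X$. The natural maps $X_i\to X$ are $1$-Lipschitz. Their restrictions to $X_i\setminus Y_i$ are injective local isometries onto disjoint open sets, whose union has full measure. Since $Y_i$ is compact, bounded sets in $X$ have bounded preimages. Hence $X$ is proper and has at most exponential volume growth.

Let $f\in\F$ with $|\nabla f|\leq1$. Both components have $1$-Lipschitz representatives. They agree $\sigma$-a.e.\ on $Y$, hence everywhere on $Y$. So $f$ is $1$-Lipschitz on $X$.

Next we show that Lipschitz functions are dense in $\F$, by the usual Bakry-Emery interpolation. Let $f\in L^2\cap L^\infty$, and let $\varphi\in L^1$ be admissible in \eqref{eq:be}. The function $s\mapsto\int(e^{(t-s)L}f)^2e^{sL}\varphi\,d\m$ has derivative $2G(s)$, where
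\[
G(s)=\int|\nabla e^{(t-s)L}f|^2e^{sL}\varphi\,d\m .
\]
Proposition \ref{prop:be} gives $G'\geq2KG$. Hence $G(0)\leq C_t\|f\|_\infty^2\|\varphi\|_1$, that is, $|\nabla e^{tL}f|$ is bounded. After a cutoff, we see that Lipschitz functions on $X$ with bounded support are dense in $\F$.

Every such function belongs to $\F$, and its slope in $X$ equals $|\nabla f|$ a.e. By relaxation, the Cheeger energy of $X$ is $\frac12\int|\nabla f|^2d\m$ with domain $\F$. All hypotheses of Theorem \ref{th:be} now hold, so $X$ is an $RCD(K,N)$ space.

\subsection{Necessity}\label{sec:nec}
Assume that $X$ is $RCD(K,N)$, and write $\sigma_1=\vartheta\sigma_0$ with $0<\vartheta<\infty$. For $\sigma_0$-a.e.\ $y$, the two needles at $y$ form a geodesic $\Gamma_y$ with $u(\Gamma_y(t))=t$. We have
\[
\m=\int_Y(\Gamma_y)_\#(h_ydt)\,d\sigma_0,\qquad h_y(t)=\begin{cases}h^0_y(t)&t>0,\\ \vartheta(y)h^1_y(-t)&t<0.\end{cases}
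\]
For a.e.\ $y$, the geodesic $\Gamma_y$ contains a point $x$ for which $R_u(x)$ is a single ray, so $\Gamma_y$ lies in that ray. Different $\Gamma_y$ lie in different rays, because they are disjoint for $t>0$.

By uniqueness of the disintegration, $h_y$ is a $CD(K,N)$ density for a.e.\ $y$. Its continuity at $0$ gives $\vartheta=1$. Semiconcavity of $\log h_y$ at $0$ gives $-H_0(y)\leq H_1(y)$. This completes the proof of Theorem \ref{th:glue}.\qed

\section{Proof of Theorem \ref{th:double} and Theorem \ref{th:concave}}\label{sec:last}

\subsection{Doubling}
If $Y$ is a boundary with $H\geq0$, apply Theorem \ref{th:glue} with $\I=\mathrm{id}$.

Conversely, let the double $\hat X$ be $RCD(K,N)$, and let $u$ be the signed distance to $Y$. Each needle $\gamma_\alpha$ and its mirror image form a geodesic $\Gamma_\alpha$ with $u(\Gamma_\alpha(t))=t$. As in Section \ref{sec:nec}, $t\mapsto h_\alpha(|t|)$ is a $CD(K,N)$ density for a.e.\ $\alpha$. Hence $H\geq0$, and (B1) holds.

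Suppose that $\alpha\neq\beta$ have the same foot point, and let $x=\Gamma_\alpha(t)$ with $t>0$. For small $s>0$, the set $R_u(x)$ contains the distinct points $\Gamma_\alpha(-s)$ and $\Gamma_\beta(-s)$. They have the same value of $u$, so $R_u(x)$ is not a single ray. Such points $x$ form a null set, and (B2) follows.

Let $f\in\D$. Its even extension $\hat f$ is Lipschitz. Testing on each half separately shows that $\hat f$ lies in the domain of the Laplacian of $\hat X$. By Lemma \ref{lem:diff}, the even function $\hat f\circ\Gamma_\alpha$ is $C^1$ near $0$ for a.e.\ $\alpha$. So \eqref{eq:N} holds, and Proposition \ref{prop:short} gives (B3). This proves Theorem \ref{th:double}. Corollary \ref{cor} is now immediate.\qed

\subsection{Concave pieces}\label{sec:concave}
Let $Y$ be a boundary of an $RCD(K,N)$ space. Let $\Pi\geq0$ be a bounded symmetric bilinear form on the tangent module of $(Y,d,\sigma)$. We call $\Pi$ a \emph{lower bound for the second fundamental form} if, for all test functions $f$, the measure $\mathbf\Gamma_2(f)$ of \cite{Gig} satisfies
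\[
\mathbf\Gamma_2(f)|_Y\geq\Pi(\nabla_Yf,\nabla_Yf)\,\sigma .
\]
The form $\Pi=0$ always qualifies. On a smooth convex boundary, so does the classical second fundamental form.

\begin{proof}[Proof of Theorem \ref{th:concave}]
{\bf 1.} We claim that Theorem \ref{th:reilly} holds for both types of pieces, with the additional term
\begin{equation}\label{eq:Pi}
\int_Y\varphi\,\Pi(\nabla_Yf,\nabla_Yf)\,d\sigma
\end{equation}
on the right side of \eqref{eq:reilly}.

In case (a) we have $\m(Y)=0$, so \eqref{eq:Pi} can be added in Theorem \ref{th:han} for test functions. For $f\in\D$ we have $\nabla_YP_tf\to\nabla_Yf$ in measure, by \eqref{eq:ident} and Lemma \ref{lem:trace}. Fatou's lemma therefore extends the improved inequality to $\D$, and the term carries over to \eqref{eq:layer}. It survives Step 3 of the proof of Theorem \ref{th:reilly} by Fatou's lemma, and Step 4 by strong convergence.

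In case (b) let the data be smooth, and let $\nu$ be the inner unit normal. With the weighted Laplacians $\Delta$ and $\Delta_Y$, we have on $Y$
\[
\tfrac12\partial_\nu|\nabla f|^2=\la\nabla_Yw,\nabla_Yf\ra+\Pi(\nabla_Yf,\nabla_Yf)+w\big(\Delta f-\Delta_Yf+Hw\big).
\]
Multiply the pointwise Bochner inequality by $\varphi$ and integrate by parts. This gives the claim, as in the weighted Reilly formula \cite{KM}. The other boundary components are convex and carry the Neumann condition, so they contribute a nonnegative term.

Regular data can be approximated boundedly by smooth data, preserving nonnegativity. By elliptic regularity the solutions converge in $W^{2,2}(X)$ and their traces in $W^{1,2}(Y)$. Their gradients are bounded in $L^4$ by the Gagliardo-Nirenberg inequality. This proves the claim.

For a piece of type (b), elliptic regularity also bounds $\|Tf\|_{W^{1,2}(Y)}$ in terms of $\tau,\lambda,\|g\|_\infty$ and $\|k\|_\infty$. This replaces \eqref{eq:contr} in the fixed point argument of Lemma \ref{lem:coupled}.

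{\bf 2.} We repeat Sections \ref{sec:coupled}--\ref{sec:concl}, for large $\lambda$. The only change is the additional integrand $\sum_i\Pi_i(\nabla_Yf_i^\lambda,\nabla_Yf_i^\lambda)$ next to $2E_\lambda$ in \eqref{eq:sum1} and \eqref{eq:I1}. Since $\Pi_0+\Pi_1\geq0$ and $\lambda\delta=\lambda^{1/2}$, this integrand is at least
\[
-C|\nabla_Y[f^\lambda]|\big(|\nabla_Yf_0^\lambda|+|\nabla_Yf_1^\lambda|\big)\geq-C\lambda^{-1/4}E_\lambda .
\]
For large $\lambda$ it is absorbed by one of the two copies of $E_\lambda$. The rest of the proof is unchanged.
\end{proof}

\end{document}
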